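# Cohen forcing may lie below every c.c.c. forcing which adds an unbounded real

Claude

*Autonomous unpublished manuscript*

Shelah [Sh 480] proved that a c.c.c. Souslin forcing adds a Cohen real as soon as it adds an unbounded one. In ZFC the word "Souslin" cannot be deleted: under CH, Mathias forcing with a Ramsey ultrafilter is a counterexample. What remains to ask (compare the problem list in [Sh 630]) is:

(∗) Is it consistent that *every* c.c.c. forcing which adds an unbounded real adds a Cohen real?

This is one half of Prikry's question whether, consistently, each nontrivial c.c.c. forcing adds a Cohen or a random real. Veličković [Ve] considered a modified form of that question, with Maharam algebras in place of measure algebras. By Talagrand [Ta] the two classes differ.

(∗∗) Is it consistent that every c.c.c. complete Boolean algebra adds a Cohen real or is a Maharam algebra?

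We answer both questions positively.

The first main result (1.9) is a theorem of ZFC. It says that an inequality between two cardinal invariants gives the conclusion of (∗) for every forcing with no antichain of size continuum. The inequality is consistent (2.6), and this chain condition is the weakest possible. For c.c.c. forcing the continuum can be arbitrarily large (2.3).

The second main result (3.4) gives (∗∗) from a supercompact cardinal. Some large cardinal is necessary for this, by Farah and Veličković [FaVe]. With no large cardinals, it is consistent that every atomless c.c.c. forcing adds a Cohen real or a generic for an atomless Maharam algebra (3.6).

Earlier answers concern restricted classes of forcings. For σ-centered forcing, (∗) follows from Błaszczyk and Shelah [BłSh] together with Shelah's model without nowhere dense ultrafilters [Sh 594]. Cancino-Manríquez and Zapletal [CaZa] obtained such a model with large continuum. Rosłanowski and Shelah [RoSh] treated forcings of size less than the continuum. For arbitrary c.c.c. forcing, Shelah [Sh 723] obtained the weaker conclusion that the Laver property fails. The dichotomy in (∗∗) was known for definable forcing ([FaZa], [Ve]), and for weakly distributive algebras under the P-ideal dichotomy ([BJP], [Ve]). We use the latter work in §3.

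Two ideas come from [Sh 480] and [Sh 723]: reading a Cohen real by concatenating strings attached to the values of an unbounded real, and playing an almost disjoint family against the chain condition. Another comes from Chodounský and Guzmán [ChGu] (see also [CGV]), who destroy P-points using the partial sums of a Silver real modulo a fixed number. Our new step is to use partial *products* in a group of homeomorphisms which can squeeze almost all of the Cantor set into any open set.

## §1 If cof(𝓜) < cov(𝔼), a 𝔠-c.c. forcing which adds an unbounded real adds a Cohen real

**1.1 Notation:**

1) $\mathfrak c=2^{\aleph_0}$, and $\mathrm{cof}(\mathcal M)$ is the least size of a cofinal family of meagre subsets of $2^\omega$. A forcing is $\lambda$-c.c. if it has no antichain of size $\lambda$.

2) For $t\in 2^{<\omega}$, $[t]=\{x\in2^\omega:t\subseteq x\}$. The set of strictly increasing members of $\omega^\omega$ is $\omega^{\uparrow\omega}$.

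3) $(\forall^\infty i)$ means "for all but finitely many $i$", and $g\le^*f$ means $(\forall^\infty i)\,g(i)\le f(i)$.

4) A real $g$ in an extension is *unbounded* if $g\le^*f$ for no ground model $f$. Replacing $g(i)$ by $\sum_{l\le i}(g(l)+1)$, we always assume $g\in\omega^{\uparrow\omega}$.

5) Borel sets and continuous maps are reinterpreted in extensions through their codes.

**1.2 Definition:**

1) Fix a countable group $\Gamma$ of homeomorphisms of $2^\omega$ such that, for all clopen $C,C'\notin\{\emptyset,2^\omega\}$, some $\gamma\in\Gamma$ maps $C$ onto $C'$. Such a group exists because there are countably many clopen sets and any two nonempty ones are homeomorphic. Write $\Gamma=\bigcup_k\Gamma_k$ as an increasing union of finite sets, with $1\in\Gamma_0$ and $|\Gamma_0|\ge2$.

2) Define finite subsets of $\Gamma$ by induction:
$$\Pi_0=\{1\},\qquad F_k=\{v^{-1}\gamma u: u,v\in\Pi_k,\ \gamma\in\Gamma_k\},\qquad \Pi_{k+1}=\{u\delta:u\in\Pi_k,\ \delta\in F_k\}.$$
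Note that $\Gamma_0\subseteq F_k$. Let $Z=\prod_kF_k$.

3) $\mathbb E$ is the set of partial functions $p$ on $\omega$ with coinfinite domain such that $p(k)\in F_k$ for $k\in\mathrm{dom}(p)$. A condition $q$ is stronger than $p$ if $q\supseteq p$. The places outside $\mathrm{dom}(p)$ are *free* in $p$.

So $\mathbb E$ is a Silver forcing with growing finite alphabets, like Miller's infinitely equal forcing [Mi].

**1.3 Definition:** Fix $o\in2^\omega$ and let $z\in Z$.

1) For $i\le k$ let $z[i,k)=z(i)z(i+1)\cdots z(k-1)$, the empty product being $1$. As $1\in F_l$ for all $l$, we have $z[i,k)\in\Pi_k$.

2) $c_z(k)\in2^\omega$ is the image of $o$ under $z[0,k)$, and $s_z(k)=c_z(k)\restriction k$.

3) The continuous map $\varphi_z:\omega^{\uparrow\omega}\to2^\omega$ is
$$\varphi_z(g)=s_z(g(0))^\frown s_z(g(1))^\frown s_z(g(2))^\frown\cdots.$$

**1.4 Lemma:** Let $p\in\mathbb E$ and let $M\subseteq2^\omega$ be a meagre $F_\sigma$ set. *Then* there are conditions $q_S\supseteq p$ and Borel sets $A_S\subseteq\omega^{\uparrow\omega}$, for infinite $S\subseteq\omega$, such that:

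(a) if $q_S\subseteq z\in Z$ and $\varphi_z(g)\in M$, then $g\in A_S$;

(b) if $S_0,S_1,S_2$ are pairwise almost disjoint, then there is $f\in\omega^\omega$ such that $g\le^*f$ for all $g\in A_{S_0}\cap A_{S_1}\cap A_{S_2}$.

Clause (a), and clause (b) for the given $f$, are $\Pi^1_1$ statements. So they hold also for $z$ and $g$ in any generic extension.

The combinatorial part of the proof is the following.

**1.5 Claim:** Let $p\in\mathbb E$ and let $O_0\supseteq O_1\supseteq\cdots$ be dense open subsets of $2^\omega$. *Then* for each infinite $S\subseteq\omega$ we can choose a condition $q_S\supseteq p$, a set $E_S\subseteq\omega$ and a nondecreasing $h_S\in\omega^\omega$ with $h_S(n)\ge n$, so that:

(a) if $q_S\subseteq z\in Z$, $k>h_S(n)$ and $k\notin E_S$, then $[s_z(k)]\subseteq O_n$;

(b) if $S_0,S_1,S_2$ are pairwise almost disjoint, then $E_{S_0}\cap E_{S_1}\cap E_{S_2}$ is finite.

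*Proof:* Let $y\in Z$ extend $p$ by the value $1$ at every free place. Fix pairwise disjoint nonempty clopen sets $R_j\subseteq2^\omega$ for $j<\omega$.

By induction on $j$ we choose places $a_0<b_0<a_1<b_1<\cdots$ free in $p$, and elements $\gamma_j\in\Gamma$. Let $a_j$ be any free place above the ones already chosen. The set $\bigcap\{w^{-1}[O_j]:w\in\Pi_{a_j+1}\}$ is dense and open, so it contains a clopen set $C_j\notin\{\emptyset,2^\omega\}$. Choose $\gamma_j$ mapping $2^\omega\setminus R_j$ onto $C_j$. Then
$$K_j=\bigcup\{w[C_j]:w\in\Pi_{a_j+1}\}$$
is a compact subset of $O_j$. Choose a free place $b_j>a_j$ so large that $\gamma_j\in\Gamma_{b_j}$ and

$\otimes_1\qquad [x\restriction b_j]\subseteq O_j$ for every $x\in K_j$.

Put
$$\delta_j=y[a_j+1,b_j)^{-1}\,\gamma_j\,y[0,b_j).$$
By 1.2(2) and 1.3(1), $\delta_j\in F_{b_j}$.

Now let $S\subseteq\omega$ be infinite. For $j\in S$ let $j^+$ be the next member of $S$. Define $q_S$ as follows. Its free places are the $a_j$ for $j\in S$. It has the value $\delta_j$ at $b_j$ for $j\in S$. Elsewhere it agrees with $y$. Clearly $p\subseteq q_S\in\mathbb E$. Let
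$$E_S=\bigcup_{j\in S}\Big((a_j,b_j]\ \cup\ \{k\in(b_j,a_{j^+}]:c_y(k)\in R_j\}\Big),$$
and let $h_S(n)=a_j$, where $j=\min(S\setminus n)$.

To check (a), let $z,k,n$ be as there. There is $j\in S$ with $j\ge n$ and $a_j<k\le a_{j^+}$. Since $k\notin E_S$, we have $k>b_j$ and $c_y(k)\notin R_j$. Let $w=z[0,a_j+1)\in\Pi_{a_j+1}$. Strictly between $a_j$ and $a_{j^+}$, the functions $z$ and $y$ can differ only at $b_j$, and $y(b_j)=1$. Hence

$\otimes_2\qquad z[0,k)=w\cdot y[a_j+1,b_j)\cdot\delta_j\cdot y[b_j+1,k)=w\,\gamma_j\,y[0,k).$

So $c_z(k)=w(\gamma_j(c_y(k)))\in w[C_j]\subseteq K_j$. By $\otimes_1$, $[s_z(k)]\subseteq O_j\subseteq O_n$.

To check (b), choose $m$ such that the sets $S_l\setminus m$ ($l<3$) are pairwise disjoint. Suppose that $k>\max_l h_{S_l}(m)$ belongs to all three sets $E_{S_l}$. Then for each $l<3$ there is $j_l\in S_l\setminus m$ such that
$$k\in(a_{j_l},b_{j_l}]\quad\text{or}\quad c_y(k)\in R_{j_l}.$$
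The three numbers $j_l$ are distinct. But $k$ lies in at most one interval $(a_j,b_j]$, and $c_y(k)$ lies in at most one $R_j$. This is a contradiction. ∎₁.₅

**1.6 Proof of Lemma 1.4:** Write $M=\bigcup_nN_n$ as an increasing union of closed nowhere dense sets. Let
$$O_n=\{x\in2^\omega: t^\frown x\notin N_n\text{ for every }t\in2^{<\omega}\text{ of length}\le n^2\}.$$
These sets are dense, open and decreasing. Take $q_S,E_S,h_S$ from 1.5 and put
$$A_S=\big\{g\in\omega^{\uparrow\omega}:(\forall^\infty i)\,\big[\,g(i+1)\le h_S(g(i))\ \text{ or }\ g(i+1)\in E_S\,\big]\big\}.$$

(a) Let $q_S\subseteq z$ and $g\notin A_S$. By 1.5(a), for infinitely many $i$ we have $[s_z(g(i+1))]\subseteq O_{g(i)}$. For such an $i$ write $\varphi_z(g)=t^\frown x$, where $t=s_z(g(0))^\frown\cdots{}^\frown s_z(g(i))$. The length of $t$ is $g(0)+\dots+g(i)\le g(i)^2$, and $x\in O_{g(i)}$. So $\varphi_z(g)\notin N_{g(i)}$. As the $N_n$ increase, $\varphi_z(g)\notin M$.

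(b) Let $h=\max(h_{S_0},h_{S_1},h_{S_2})$ and let $g$ belong to the three sets. By 1.5(b), for all large $i$ the number $g(i+1)$ lies outside one of the $E_{S_l}$. So there is $i_0$ such that $g(i+1)\le h(g(i))$ for all $i\ge i_0$. Writing $h^i$ for the $i$-th iterate, for $i\ge g(i_0)\ge i_0$ we get
$$g(i)\le h^{i-i_0}(g(i_0))\le h^i(i).$$
So $f(i)=h^i(i)$ is as required. ∎₁.₄

**1.7 Claim:** Let the sets $A_S$ be as in 1.4, and let $\mathcal S$ be an infinite almost disjoint family of infinite subsets of $\omega$. Work in $V$ or in a generic extension of $V$. Suppose that $P$ is $|\mathcal S|$-c.c. and $\Vdash_P$ "$\dot g$ is unbounded". *Then* $\Vdash_P\dot g\notin A_S$ for some $S\in\mathcal S$.

*Proof:* By 1.4(b), $P$ forces that $\{S\in\mathcal S:\dot g\in A_S\}$ has at most two members. Take a maximal antichain of conditions deciding this set. The antichain has size less than $|\mathcal S|$, so some $S\in\mathcal S$ belongs to none of the decided values. ∎₁.₇

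**1.8 Definition:** $\mathrm{cov}(\mathbb E)$ is the least size of a family $\mathcal D$ of dense subsets of $\mathbb E$ such that no $z\in Z$ extends a member of every $D\in\mathcal D$.

The dense sets $\{q:q\not\subseteq z\}$, for $z\in Z$, show that $\mathrm{cov}(\mathbb E)\le\mathfrak c$.

**1.9 Conclusion:** Assume $\mathrm{cof}(\mathcal M)<\mathrm{cov}(\mathbb E)$. Let $P$ be any $\mathfrak c$-c.c. forcing, and suppose $\Vdash_P$ "$\dot g$ is unbounded". *Then* for some $z\in Z$,
$$\Vdash_P\text{“}\varphi_z(\dot g)\text{ is a Cohen real over }V\text{”}.$$

*Proof:* For a meagre $F_\sigma$ set $M$ let
$$D_M=\{q\in\mathbb E:\ \Vdash_P\varphi_z(\dot g)\notin M\text{ whenever }q\subseteq z\in Z\}.$$
This set is dense. Indeed, given $p$, apply 1.4, and then 1.7 with an almost disjoint family of size $\mathfrak c$. We get $S$ with $\Vdash_P\dot g\notin A_S$, and $q_S\in D_M$ by 1.4(a).

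Let $M$ range over a cofinal family of $\mathrm{cof}(\mathcal M)$ meagre $F_\sigma$ sets. By the assumption, some $z$ extends a member of each of these $D_M$. Then $\varphi_z(\dot g)$ is forced to avoid every meagre Borel set coded in $V$. ∎₁.₉

**1.10 Remark:**

1) "$\mathfrak c$-c.c." cannot be weakened to "$\mathfrak c^+$-c.c.". Laver forcing has size $\mathfrak c$, and it adds a dominating real and no Cohen real.

2) The inequality $\mathrm{cof}(\mathcal M)<\mathfrak c$ is necessary, even for σ-centered $P$. If $\mathrm{cof}(\mathcal M)=\mathfrak c$, there is a nowhere dense ultrafilter [Br]. Hence some atomless σ-centered forcing adds no Cohen real [BłSh], and every atomless σ-centered forcing adds an unbounded real (see [RoSh]).

## §2 The inequality is consistent, and for c.c.c. forcing the continuum may be large

**2.1 Definition:**

1) A forcing is *Cohen preserving* if every dense open subset of $2^{<\omega}$ in the extension contains a dense set from the ground model. A forcing which adds no reals has this property.

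2) For a set $u$, $\mathbb E_u$ is the countable support product of copies of $\mathbb E$ indexed by $u$. We regard a condition as a countable partial function on $u\times\omega$, each of whose columns belongs to $\mathbb E$.

**2.2 Claim:**

1) $\mathbb E_u$, and in particular $\mathbb E$, is proper and Cohen preserving.

2) After a proper Cohen preserving forcing, every meagre set is contained in a meagre $F_\sigma$ set coded in the ground model.

*Proof:* 1) This is the usual fusion argument. Let $v$ be a finite set of places free in $p$, and let $D$ be dense and open. There are only finitely many assignments $\sigma$ of values to $v$. Treat them one after another: add $\sigma$ to the current condition, extend the result into $D$, and erase the values on $v$. We obtain $p'\supseteq p$, leaving $v$ free, such that $p'\cup\sigma\in D$ for all $\sigma$.

Given dense open sets $D_n$, repeat this to obtain $p=p_0\subseteq p_1\subseteq\cdots$ and finite sets $v_0\subseteq v_1\subseteq\cdots$. Here $v_n$ is free in $p_{n+1}$, and $p_{n+1}\cup\sigma\in D_n$ for all assignments $\sigma$ on $v_n$. By bookkeeping, arrange that $\bigcup_nv_n$ contains infinitely many places in every column used by some $p_n$. Then $q=\bigcup_np_n$ is a condition. For each $n$, it forces that one of the conditions $p_{n+1}\cup\sigma$ is in the generic filter.

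For properness, let the $D_n$ list the dense open sets of a countable elementary submodel containing $p$, and perform each step inside the submodel.

For Cohen preservation, let $\dot O$ name a dense open subset of $2^{<\omega}$, and list $2^{<\omega}$ as $\langle t_n:n<\omega\rangle$. At step $n$, start with the string $t_n$. When treating $\sigma$, extend both the condition and the current string so that the string is forced into $\dot O$. Let $t_n'$ be the final string. Then $\{t'_n:n<\omega\}$ is dense, and $q$ forces that it is contained in $\dot O$.

2) By 2.1(1), every nowhere dense set is contained in a closed nowhere dense set coded in the ground model. By properness, any countably many such codes belong to one countable ground model set of such codes. ∎₂.₂

**2.3 Conclusion:** Assume CH and let $\kappa=\kappa^{\aleph_0}\ge\aleph_2$. *Then* $\mathbb E_\kappa$ preserves cardinals and forces that $\mathfrak c=\kappa$ and that every c.c.c. forcing which adds an unbounded real adds a Cohen real.

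*Proof:* By CH and the Δ-system lemma, $\mathbb E_\kappa$ is $\aleph_2$-c.c. As it is proper, it preserves cardinals, and every real has a name made of countably many conditions. The generic elements $z_\beta\in Z$ ($\beta<\kappa$) are distinct. So $\mathfrak c=\kappa$ in the extension $V[G]$.

In $V[G]$, let $P$ be c.c.c. Passing below a condition, assume $\Vdash_P$ "$\dot g$ is unbounded". Let $J$ be the set of Borel codes $A\in V$ such that $\Vdash_P\dot g\notin A$. It is a subset of a ground model set of size $\aleph_1$. By the $\aleph_2$-c.c., $J\in V[G\restriction u]$ for some $u\subseteq\kappa$ in $V$ of size $\aleph_1$. Fix $\beta\in\kappa\setminus u$. By the product lemma, the $\beta$-th coordinate of $G$ is generic for $\mathbb E^V$ over $V[G\restriction u]$.

Let $M$ be a meagre $F_\sigma$ set coded in $V$. Let $D$ be the set of $q\in\mathbb E^V$ such that, for some $A\in J$,
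$$V\models\text{“}\varphi_z^{-1}[M]\subseteq A\text{ whenever }q\subseteq z\in Z\text{”}.$$
Then $D\in V[G\restriction u]$. To see that $D$ is dense in $\mathbb E^V$, apply 1.4 in $V$, and then 1.7 in $V[G]$ with an uncountable almost disjoint family from $V$.

So $z_\beta$ extends a member of $D$. The displayed statement is $\Pi^1_1$, hence $\Vdash_P\varphi_{z_\beta}(\dot g)\notin M$. By 2.2, the sets $M$ coded in $V$ are cofinal among the meagre sets of $V[G]$. So $\varphi_{z_\beta}(\dot g)$ is forced to be Cohen over $V[G]$. ∎₂.₃

To get the inequality of 1.9 we iterate, using the following results of Shelah. The $\aleph_2$-p.i.c. is his properness isomorphism condition, of which we need only the properties stated here.

**2.4 Fact:**

1) ([Sh f, VI 2.15D]) A countable support iteration of proper Cohen preserving forcings is proper and Cohen preserving.

2) ([Sh f, VIII §2]) Assume CH. Every proper forcing of size $\aleph_1$ has the $\aleph_2$-p.i.c. A countable support iteration of length $\omega_2$ of proper forcings with the $\aleph_2$-p.i.c. is $\aleph_2$-c.c., and its proper initial segments preserve CH.

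**2.5 Claim:** Assume CH. Let $\langle P_\alpha,\dot Q_\alpha:\alpha<\omega_2\rangle$ be a countable support iteration of proper Cohen preserving forcings with the $\aleph_2$-p.i.c. Suppose that $\dot Q_\alpha$ names $\mathbb E$ for a stationary set of $\alpha$ of cofinality $\omega_1$. Write $W_\alpha$ for the extension by $P_\alpha$, and $W$ for the final extension. *Then*:

1) For each set of reals $X\in W$ there is a club of $\omega_2$ such that, for every $\alpha$ of cofinality $\omega_1$ in it, $X\cap W_\alpha\in W_\alpha$ and
$$(H(\aleph_1)^{W_\alpha},\in,X\cap W_\alpha)\prec(H(\aleph_1)^W,\in,X).$$

2) $W\models\aleph_1=\mathrm{cof}(\mathcal M)<\mathrm{cov}(\mathbb E)=\mathfrak c=\aleph_2$.

*Proof:* 1) Each $W_\beta$ with $\beta<\omega_2$ has $\aleph_1$ reals, and by properness no new real appears at a stage of uncountable cofinality. For each $\beta$ fix $\aleph_1$ names listing the reals of $W_\beta$. For each of these names fix a maximal antichain deciding whether it belongs to $\dot X$. By the $\aleph_2$-c.c., all the antichains chosen for $\beta$ lie in a single $P_{\beta'}$ with $\beta'<\omega_2$. Take $\alpha$ closed under $\beta\mapsto\beta'$ and such that $\bigcup_{\beta<\alpha}H(\aleph_1)^{W_\beta}$ is closed under Skolem functions for $(H(\aleph_1)^W,\in,X)$.

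2) By 2.4(1) and 2.2(2), $\mathrm{cof}(\mathcal M)=\aleph_1$, and clearly $\mathfrak c\le\aleph_2$. Let $D_\xi$ ($\xi<\omega_1$) be dense subsets of $\mathbb E$ in $W$. Stationary subsets of $\omega_2$ are preserved, by the $\aleph_2$-c.c. So by (1) there is $\alpha$ such that $Q_\alpha=\mathbb E^{W_\alpha}$ and each $D_\xi\cap W_\alpha$ belongs to $W_\alpha$ and is dense in $Q_\alpha$. The generic $z$ added at stage $\alpha$ extends a member of each $D_\xi$. ∎₂.₅

**2.6 Conclusion:** It is consistent relative to ZFC that $\mathfrak c=\aleph_2$ and every $\mathfrak c$-c.c. forcing which adds an unbounded real adds a Cohen real.

*Proof:* Iterate $\mathbb E$ over a model of CH, and apply 2.5 and 1.9. ∎₂.₆

**2.7 Remark:**

1) This gives another proof of the theorem of [Sh 480]. By 1.4 and 1.13 of that paper, being a c.c.c. Souslin forcing is absolute, and for such a forcing so are adding an unbounded real and adding a Cohen real. So we may first force CH and then apply 2.3.

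2) A half Cohen real (one which agrees infinitely often with each old member of $\omega^\omega$) is unbounded. So in the models of 2.3 and 2.6, every c.c.c. forcing which adds a half Cohen real adds a Cohen real.

3) By the results quoted in 1.10(2), these models have no nowhere dense ultrafilters. Unlike those of [Sh 594] and [CaZa], they are obtained from a single Borel forcing.

## §3 Every atomless c.c.c. forcing may add a Cohen real or a Maharam real

**3.1 Definition:**

1) A complete Boolean algebra $B$ is a *Maharam algebra* if it carries a strictly positive submeasure $\nu$ such that $\nu(b_n)\to0$ whenever $b_n$ decreases to $0$. A c.c.c. complete algebra is *weakly distributive* if it adds no unbounded real. We write $B^+=B\setminus\{0\}$.

2) An ideal $I$ of countable subsets of a set $X$, containing the finite sets, is a *P-ideal* if any countably many members of $I$ are almost contained in one member of $I$. A set is *orthogonal* to $I$ if it has finite intersection with every member of $I$.

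3) $I(B)$ is the family of countable $C\subseteq B^+$ such that $\bigwedge\{\bigvee(C\setminus e):e\text{ finite}\}=0$.

**3.2 Fact:**

1) ([BJP, §3]; see also [Ve]) Let $B$ be a weakly distributive c.c.c. complete Boolean algebra. Then:

- (a) $I(B)$ is a P-ideal;
- (b) no uncountable $Y\subseteq B^+$ has all its countable subsets in $I(B)$;
- (c) if $B^+$ is a countable union of sets orthogonal to $I(B)$, then $B$ is a Maharam algebra.

2) ([AbTo], [To]) Let $I$ be a P-ideal on $X$, and suppose $X$ is not a countable union of sets orthogonal to $I$. Then there is a proper forcing $Q_I$ which adds no reals and adds an uncountable $Y\subseteq X$ all of whose countable subsets are in $I$. If CH holds and $|X|=\aleph_1$, then $Q_I$ can be taken to have size at most $2^{\aleph_1}$ and to satisfy the $\aleph_2$-p.i.c.

**3.3 Claim:** Assume $\mathrm{cof}(\mathcal M)<\mathrm{cov}(\mathbb E)$ and let $B$ be a c.c.c. complete Boolean algebra. *Then* there is $b\in B$ such that $B\restriction(-b)$ is weakly distributive and, if $b\ne0$, the Cohen algebra is a complete subalgebra of $B\restriction b$.

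*Proof:* Let $b$ be the Boolean value of "there is an unbounded real", and suppose $b\neq 0$. By 1.9 there is a name $\dot c$ which $b$ forces to be a Cohen real. The map $A\mapsto b\wedge\|\dot c\in A\|$ induces a σ-homomorphism from the Cohen algebra into $B\restriction b$, which is complete by the c.c.c. Its range is a complete subalgebra isomorphic to a nonzero principal ideal of the Cohen algebra, and so to the Cohen algebra itself. ∎₃.₃

**3.4 Conclusion:** If a supercompact cardinal is consistent, then so is the following. Every c.c.c. complete Boolean algebra has the form $B_0\times B_1$, where $B_0$ is a Maharam algebra and $B_1$ has the Cohen algebra as a complete subalgebra (either factor may be absent).

*Proof:* Start from CH and a supercompact $\kappa$. Perform Baumgartner's countable support iteration for PFA, but use the forcing offered by the Laver function only when it is proper and Cohen preserving. By 2.4(1) and 2.2(2), the extension satisfies $\mathrm{cof}(\mathcal M)=\aleph_1$. Like properness, Cohen preservation passes to a sufficiently closed inner model. So Baumgartner's argument gives:

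$\otimes\quad$ for every proper Cohen preserving $Q$ and any $\aleph_1$ dense subsets of $Q$, some filter meets all of them.

Applied to $\mathbb E$, this gives $\mathrm{cov}(\mathbb E)>\aleph_1$. So 3.3 applies, and it remains to show that each weakly distributive c.c.c. complete $B$ is a Maharam algebra.

Suppose $B$ is not. By 3.2(1)(a),(c), the forcing $Q_{I(B)}$ of 3.2(2) exists. It adds no reals, so it is Cohen preserving. Let $\dot e$ name an injection of $\omega_1$ into $Y$. Each $\dot e\restriction\delta$, for $\delta<\omega_1$, is forced to belong to the ground model and to have its range in $I(B)$. Apply $\otimes$ to the dense sets deciding these restrictions. We obtain an uncountable set contradicting 3.2(1)(b). ∎₃.₄

For algebras generated by one real, the large cardinal can be avoided.

**3.5 Lemma:** The conjunction of the following is consistent relative to ZFC:

(a) $\mathrm{cof}(\mathcal M)<\mathrm{cov}(\mathbb E)$;

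(b) there is no Souslin tree;

(c) if $J$ is a σ-ideal of Borel subsets of $2^\omega$ and $\mathrm{Borel}/J$ is c.c.c. and weakly distributive, then $\mathrm{Borel}/J$ is a Maharam algebra.

*Proof:* Start from $V=L$, and split $\{\alpha<\omega_2:\mathrm{cf}(\alpha)=\omega_1\}$ into stationary sets $T_0,T_1$. We define an iteration as in 2.5, with iterands of size at most $\aleph_2$. It is then $\aleph_2$-c.c. and has a dense subset of size $\aleph_2$.

Along the construction, use $\diamondsuit(T_1)$ in the usual way to guess the antichains described in the proof of 2.5(1). This provides sets of reals $X_\alpha\in W_\alpha$, for $\alpha\in T_1$, such that

$\otimes_1\quad$ for each set of reals $X\in W$, the set $\{\alpha\in T_1:X\cap W_\alpha=X_\alpha\}$ is stationary.

The iterands are as follows.

- At $\alpha\in T_0$, force with $\mathbb E$.
- At successor stages, force with Souslin trees, following a bookkeeping which leaves none in $W$.
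- At $\alpha\in T_1$, suppose that in $W_\alpha$ the set $X_\alpha$ is the set of codes of a σ-ideal whose quotient algebra $B_\alpha$ is c.c.c., weakly distributive and not Maharam. Then force with $Q_{I(B_\alpha)}$. This is possible by 3.2, as CH holds in $W_\alpha$.
- In all other cases, force trivially.

All the iterands are proper, Cohen preserving and have the $\aleph_2$-p.i.c. So (a) holds by 2.5, and (b) holds by construction.

For (c), let $J\in W$ be as there, identified with its set of codes, and let $B=\mathrm{Borel}/J$. Let $T$ be the stationary set of $\alpha\in T_1$ at which $X_\alpha=J\cap W_\alpha$ and the elementarity in 2.5(1) holds for $J$.

For $\alpha\in T$, the quotient $B_\alpha$ computed in $W_\alpha$ embeds into $B$, and the embedding preserves the countable joins of $W_\alpha$. So $B_\alpha$ is c.c.c., and hence complete, in $W_\alpha$. It is weakly distributive there by elementarity, since for a c.c.c. algebra this property concerns only countable sequences of codes. We claim:

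$\otimes_2\quad$ for $\alpha\in T$, $B_\alpha$ is a Maharam algebra in $W_\alpha$.

Otherwise stage $\alpha$ adds a set $Y\subseteq B_\alpha^+$ of size $\aleph_1$ whose countable subsets in $W_{\alpha+1}$ belong to $I(B_\alpha)\subseteq I(B)$. As $\aleph_1$ is preserved, every countable subset of $Y$ in $W$ is contained in one from $W_{\alpha+1}$. This contradicts 3.2(1)(b) for $B$ in $W$.

For $\alpha\in T$ choose a submeasure $\nu_\alpha\in W_\alpha$ witnessing $\otimes_2$, and regard it as a function on the Borel sets coded in $W_\alpha$. Its restriction to the clopen sets is a real of $W_\alpha$, so it belongs to $W_\beta$ for some $\beta<\alpha$. Each $W_\beta$ has only $\aleph_1$ reals. So by Fodor's lemma this restriction is the same for all $\alpha$ in some unbounded $T'\subseteq T$.

Let $\alpha<\alpha'$ be in $T'$. The Borel sets of $W_\alpha$ are generated in $W_\alpha$ from the clopen sets by limits of monotone sequences. Both $\nu_\alpha$ and $\nu_{\alpha'}$ commute with such limits. By induction on this generation, $\nu_{\alpha'}$ extends $\nu_\alpha$.

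Every countable sequence of Borel codes in $W$ belongs to $W_\alpha$ for some $\alpha\in T'$. Hence $\bigcup_{\alpha\in T'}\nu_\alpha$ is a continuous submeasure on the Borel sets of $W$ whose null sets are exactly the members of $J$. So $B$ is a Maharam algebra. ∎₃.₅

**3.6 Conclusion:** The following is consistent relative to ZFC, together with the statement of 2.6. Every atomless c.c.c. complete Boolean algebra has the form $B_0\times B_1$, where $B_0$ has an atomless Maharam algebra as a complete subalgebra and $B_1$ has the Cohen algebra as a complete subalgebra (either factor may be absent).

*Proof:* Work in the model of 3.5. By 3.3 it suffices to consider an atomless weakly distributive c.c.c. complete algebra $B_0$.

As there is no Souslin tree, every atomless c.c.c. forcing adds a real (see [Sh 723]). Applying this below each condition, we get a name $\dot r$ which $B_0$ forces to be a new member of $2^\omega$. Let $J=\{A:\|\dot r\in A\|=0\}$. Then $\mathrm{Borel}/J$ is isomorphic to $\{\|\dot r\in A\|:A\text{ Borel}\}$. This is a σ-subalgebra of $B_0$, hence a complete subalgebra by the c.c.c., and so it is weakly distributive. It is atomless, because an atom would decide $\dot r$. By 3.5(c) it is a Maharam algebra. ∎₃.₆

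**3.7 Remark:** With $\mathfrak c>\aleph_2$ we have proved only 2.3. We do not know whether the $\mathfrak c$-c.c. statement of 2.6, or the dichotomy of 3.6, is consistent with such a value of the continuum.
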